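# Davies' conjecture on the Hardy constant, and the largest Hardy constant of a domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hardy constant of every bounded domain in $\mathbb R^n$ is at most $1/4$. The same bound holds for the local Hardy constant at every boundary point near which the complement is not polar, and at every boundary point if $n\le3$. This settles a 1995 conjecture of E. B. Davies. More generally, for all $n\ge2$ and $1\le p<\infty$, the largest $L^p$ Hardy constant of a domain in $\mathbb R^n$ is $(\max\{p-1,n-p\}/p)^p$. No boundary regularity is assumed.

## 1. Introduction

Throughout, $n\ge2$, $\Omega\subsetneq\mathbb R^n$ is a nonempty connected open set, and $d(x)=\operatorname{dist}(x,\mathbb R^n\setminus\Omega)$. For $1\le p<\infty$, the Hardy constant and the local Hardy constant at $y\in\partial\Omega$ are

$$
H_p(\Omega)=\inf_{0\ne u\in C_c^\infty(\Omega)}\frac{\int|\nabla u|^p}{\int|u/d|^p},
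\qquad
h_p(y)=\lim_{r\downarrow0}\ \inf_{0\neq u\in C_c^\infty(\Omega\cap B(y,r))}\frac{\int|\nabla u|^p}{\int|u/d|^p}.
$$

Clearly $H_p(\Omega)\le h_p(y)$. For a half-space both equal $((p-1)/p)^p$.

Davies [5] conjectured that $h_2(y)\le1/4$ at the boundary points of an arbitrary bounded domain. (His definition of $h_2$ allows an extra term $C\int u^2$ in the numerator. This does not change the limit, since $d\le r$ on $B(y,r)$.) The conjecture is Problem 2 in Barbatis' 2023 survey [2], which also records that no proof was known of the weaker bound $H_2(\Omega)\le1/4$ for bounded domains.

### Previous results

The known upper bounds are of two kinds.

* **Domains with a good boundary point.** Davies [5] obtained the bound $1/4$ when the boundary has a smooth point or a point of convexity. Marcus, Mizel and Pinchover [16, Theorem 5] proved $H_p(\Omega)\le((p-1)/p)^p$ when some boundary point has a tangent hyperplane in a suitable sense. See also [1, 13].
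* **Bounds by dimension.** Davies and Mandouvalos [8] (see also [6]) proved $H_2(\Omega)\le(2+\alpha-n)^2/4$ when the boundary has interior Minkowski dimension $\alpha>n-2$. Robinson [17] proved weighted versions for uniform domains with Ahlfors regular boundary. This bound exceeds $1/4$ as soon as $\alpha>n-1$.

### New results

For $p>1$, call $y\in\partial\Omega$ **$p$-removable** if

$$W^{1,p}_0(\Omega\cap B)=W^{1,p}_0(B)$$

for some ball $B$ centred at $y$. Functions are always extended by zero. The equality passes to smaller balls, by multiplying with a cutoff. It is equivalent to $B\setminus\Omega$ having zero $p$-capacity [9, Chapter 2], which for $p=2$ means that $B\setminus\Omega$ is polar.

If $|B\setminus\Omega|>0$ for every ball centred at $y$, then $y$ is not $p$-removable for any $p$. Every bounded domain has such a boundary point, for example a point of $\overline\Omega$ farthest from the origin.

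**Theorem A.** *If $y\in\partial\Omega$ is not $2$-removable, then $h_2(y)\le1/4$. If $n\le3$, this holds at every $y\in\partial\Omega$. In particular, $H_2(\Omega)\le1/4$ for every bounded domain in $\mathbb R^n$, and for every domain in $\mathbb R^2$ or $\mathbb R^3$.*

For $n\ge4$ the conjecture must be read with removable points excluded, because at the centre of a punctured ball $h_2=(n-2)^2/4$. The next theorem shows that this is the worst case.

**Theorem B.** *For every $1\le p<\infty$, every $\Omega$ and every $y\in\partial\Omega$,*

$$H_p(\Omega)\le h_p(y)\le\Big(\frac{\max\{p-1,\;n-p\}}{p}\Big)^p .$$

*Equality holds throughout for the half-space if $p\ge\frac{n+1}2$, and for $\mathbb R^n\setminus\{0\}$ if $p\le\frac{n+1}2$.*

For bounded domains the half-space bound holds above a threshold in $p$, but not for all $p$. Put

$$s_n=2-\frac1{2(n-1)}.$$

**Theorem C.** *If $p\ge s_n$, then $H_p(\Omega)\le((p-1)/p)^p$ for every bounded domain $\Omega\subset\mathbb R^n$. For each $n\ge2$ there is a bounded domain in $\mathbb R^n$ for which this fails for all $p$ close enough to $1$.*

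These upper bounds follow from a weighted result. For $s\in\mathbb R$ and a nonempty open set $D\subset\Omega$, let

$$
\|u\|_{p,s}=\Big(\int_\Omega|u|^pd^{-s}\Big)^{1/p},\qquad
K_{p,s}(D)=p\inf_{u}\frac{\|d\,\nabla u\|_{p,s}}{\|u\|_{p,s}} .
$$

The infimum is over nonzero Lipschitz (equivalently, smooth) functions with compact support in $D$. The function $d$ always refers to $\Omega$. Thus $(K_{p,s}(D)/p)^p$ is the best constant $c$ in

$$c\int|u|^pd^{\beta-p}\le\int|\nabla u|^pd^{\beta},\qquad \beta=p-s,$$

and $H_p(\Omega)=(K_{p,p}(\Omega)/p)^p$.

**Theorem D.** *Let $B$ be any ball centred at $y\in\partial\Omega$, and let $D=\Omega\cap B$.*

1. *If $1\le p\le2$, $s\ge s_n$, and $y$ is not $2$-removable, then $K_{p,s}(D)\le s-1$.*
2. *If $1\le p\le s$, $s\ge2$, and $y$ is not $s$-removable, then $K_{p,s}(D)\le s-1$.*
3. *If $s\in\mathbb R$ and $1\le p\le\max\{2,s\}$, then $K_{p,s}(D)\le\max\{s-1,n-s\}$.*

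*All three bounds are sharp.*

We do not determine the optimal threshold in Theorem C, and we do not treat the weighted range $p>\max\{2,s\}$.

### Method

Lehrbäck [15] proves weighted Hardy inequalities on rough domains by substituting a power of $u$ into an inequality with a smaller exponent. He observes that this carries the sharp half-space constant to the sharp half-space constant. We use his substitution to obtain upper bounds. If a domain beats the half-space for some $p\le2$, it also does so in a *weighted quadratic* inequality, where linear potential theory applies.

Into the quadratic inequality we substitute a power of $u/\sqrt d$, where $u$ is a Green potential. A constant larger than that of the half-space forces $u$ to decay so fast that it extends harmonically across the boundary. Hence the boundary is removable (Section 3). For $p>2$ we show instead that the energy is unchanged when the complement is translated (Section 4).

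Deriving boundary decay and domain stability from the value of the Hardy constant is an idea of Davies [6, 7], in the unweighted case $p=2$. Our use of subharmonicity of the gradient is inspired by work on harmonic measure [10].

Below, $C$ denotes a positive constant that may change from line to line.

## 2. The power substitution

Part (a) of the next lemma is Lehrbäck's substitution ([14, Lemma 2.1], [15, Section 4]) with the constants retained. The two parts together also give the monotonicity theorem of Barbatis and Lamberti [3].

**Lemma 1.** *Let $D\subset\Omega$ be open and nonempty.*

*(a) If $1\le p\le q$, then $K_{p,s}(D)\le K_{q,s}(D)$.*

*(b) $|K_{p,s}(D)-K_{p,t}(D)|\le|s-t|$ for all $s,t\in\mathbb R$.*

*Proof.* Let $u\neq0$ be Lipschitz with compact support in $D$.

(a) Use $v=|u|^{q/p}$ as a test function. By Hölder's inequality,

$$
K_{p,s}(D)\,\|u\|_{q,s}^{q/p}\le p\|d\nabla v\|_{p,s}
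=q\big\||u|^{q/p-1}d\nabla u\big\|_{p,s}
\le q\|u\|_{q,s}^{q/p-1}\|d\nabla u\|_{q,s}.
$$

(b) Let $v=u\,d^{(s-t)/p}$. Then $\|v\|_{p,s}=\|u\|_{p,t}$. Since $|\nabla d|\le1$,

$$p\|d\nabla v\|_{p,s}\le p\|d\nabla u\|_{p,t}+|s-t|\,\|u\|_{p,t}.$$

Take the infimum over $u$, and then interchange $s$ and $t$. ∎

## 3. The weighted quadratic inequality

We use two classical facts about a harmonic function $u$ on an open subset of $\mathbb R^n$.

* If $u\ge0$ on a ball $B(x,R)$ in that set, then $|\nabla u(x)|\le n\,u(x)/R$.
* (Stein–Weiss [18].) The function $|\nabla u|^\gamma$ is subharmonic if $\gamma>\frac{n-2}{n-1}$. For Theorem A only the elementary case $\gamma=1$ is needed.

**Proposition 2.** *Let $s_n<s\le2$. If $K_{2,s}(\Omega\cap B)>s-1$ for some ball $B$ centred at $y\in\partial\Omega$, then $y$ is $2$-removable.*

*Proof.* Shrinking $B$ preserves the hypothesis, so we may assume that $\Omega\not\subset B$. Write $B=B(y,2r)$ and set

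$$B_1=B(y,r),\qquad D=\Omega\cap B,\qquad D_1=\Omega\cap B_1,$$

$$\theta=s-1,\qquad \gamma=2\theta-1,\qquad \kappa=K_{2,s}(D)>\theta .$$

The assumption on $s$ says that $\frac{n-2}{n-1}<\gamma\le1$. All integrals in this proof are over $D$.

By Lemma 1(b), $K_{2,2}(D)\ge\kappa-(2-s)>\gamma>0$. By density and Fatou's lemma,

$$\|v/d\|_{L^2(D)}\le C\|\nabla v\|_{L^2(D)},\qquad v\in W^{1,2}_0(D).\tag{1}$$

For $0\le f\in L^\infty(D)$, let $Gf\in W_0^{1,2}(D)$ be the weak solution of $-\Delta u=f$. By the weak maximum principle it is nonnegative and bounded.

**Step 1: decay of potentials.** We claim that for every such $f$,

$$\int (Gf)^{1+\gamma}d^{-2-\gamma}<\infty.\tag{2}$$

Let $u=Gf$ and $\rho=d+\varepsilon$, where $0<\varepsilon<1$. Since $0<s\le2$, we have $\rho^{-s}\le d^{-s}$ and $d^{2-s}\le\rho^{2-s}$. Also, $\rho$ is bounded above and away from zero on $D$. By density,

$$\frac{\kappa^2}4\int v^2\rho^{-1-\theta}\le\int|\nabla v|^2\rho^{1-\theta},\qquad v\in W^{1,2}_0(D).\tag{3}$$

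Test the equation for $u$ with $((u+\tau)^\gamma-\tau^\gamma)\rho^{-\gamma}$ and let $\tau\downarrow0$. Monotone convergence applies to the term containing $|\nabla u|^2$, and dominated convergence to the other two. We obtain

$$
\int u^{\gamma-1}|\nabla u|^2\rho^{-\gamma}-\int u^\gamma\rho^{-1-\gamma}\,\nabla u\cdot\nabla d=\frac1\gamma\int f\,(u/\rho)^\gamma .\tag{4}
$$

Here the first integrand is taken to be zero where $u=0$. In particular, the first integral is finite. Since $2\theta-2=\gamma-1$, it follows that $(u+\tau)^\theta-\tau^\theta\to u^\theta$ in $W_0^{1,2}(D)$.

We may therefore use $v=(u/\sqrt\rho)^\theta$ in (3). For this function, $v^2\rho^{-1-\theta}=u^{1+\gamma}\rho^{-2-\gamma}$ and

$$
|\nabla v|^2\rho^{1-\theta}=\theta^2\Big(u^{\gamma-1}|\nabla u|^2\rho^{-\gamma}-u^\gamma\rho^{-1-\gamma}\nabla u\cdot\nabla d+\tfrac14u^{1+\gamma}\rho^{-2-\gamma}|\nabla d|^2\Big).
$$

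Put $I_\varepsilon=\int u^{1+\gamma}\rho^{-2-\gamma}<\infty$. By (3), (4), Hölder's inequality and the bound $\rho\le2r+1$,

$$
\frac{\kappa^2-\theta^2}{4}\,I_\varepsilon\le\frac{\theta^2}\gamma\int f\,(u/\rho)^\gamma\le C\,I_\varepsilon^{\gamma/(1+\gamma)},
$$

with $C$ independent of $\varepsilon$. As $\kappa>\theta$, the numbers $I_\varepsilon$ are bounded. Monotone convergence gives (2).

**Step 2: decay of a gradient.** From now on let $u=G\mathbf 1_{D\setminus B_1}$. This function is harmonic in $D_1$.

It is also positive there. Indeed, $\Omega$ is connected and not contained in $B$, so every component of $D$ has a boundary point on $\partial B$. Every component therefore meets $B\setminus\overline{B_1}$, and the strong minimum principle applies.

The function $w=|\nabla u|^\gamma$ lies in $L^2(D)$, and it is continuous and subharmonic in $D_1$. Fix $0\le\eta\in C_c^\infty(B_1)$. We claim that

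$$\eta w/d\in L^2(D).\tag{5}$$

By mollifying the indicator of $\{d>2\varepsilon\}$, choose smooth functions $0\le\chi_\varepsilon\le1$ such that

$$\chi_\varepsilon=0\text{ on }\{d\le\varepsilon\},\qquad\chi_\varepsilon=1\text{ on }\{d\ge3\varepsilon\},\qquad|\nabla^j\chi_\varepsilon|\le C\varepsilon^{-j}\quad(j=1,2).$$

Let $0\le\varphi\in C_c^\infty(D)$ and $g=G\varphi$. Then $g\eta\chi_\varepsilon$ is a nonnegative function in $C_c^\infty(D_1)$. Since $w$ is subharmonic,

$$
0\le\int w\,\Delta(g\eta\chi_\varepsilon)=\int w\chi_\varepsilon\big(-\eta\varphi+2\nabla g\cdot\nabla\eta+g\Delta\eta\big)+R_\varepsilon,\tag{6}
$$

where

$$R_\varepsilon=\int w\big(2\nabla(g\eta)\cdot\nabla\chi_\varepsilon+g\eta\,\Delta\chi_\varepsilon\big).$$

Suppose that $\varepsilon$ is small, $x\in\operatorname{supp}\eta$, and $\varepsilon\le d(x)\le3\varepsilon$. Then $B(x,d(x))\subset D_1\setminus\operatorname{supp}\varphi$. Both $u$ and $g$ are nonnegative and harmonic in this ball, so $|\nabla u|\le nu/d$ and $|\nabla g|\le ng/d$ at $x$. Consequently

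$$
|R_\varepsilon|\le C\int \mathbf 1_{\{d\le3\varepsilon\}}\frac{u^\gamma g}{d^{2+\gamma}}
\le C\int\mathbf 1_{\{d\le3\varepsilon\}}\frac{u^{1+\gamma}+g^{1+\gamma}}{d^{2+\gamma}} .
$$

By (2), this tends to zero with $\varepsilon$. Letting $\varepsilon\to0$ in (6) and using Poincaré's inequality, we get

$$\int\eta w\varphi\le C\|\nabla g\|_{L^2},$$

with $C$ independent of $\varphi$. By (1),

$$\|\nabla g\|_{L^2}^2=\int\varphi g\le C\|d\,\varphi\|_{L^2}\|\nabla g\|_{L^2}.$$

Hence $\int\eta w\varphi\le C\|d\,\varphi\|_{L^2}$. By mollification this holds for all nonnegative $\varphi\in C_c(D)$. The choice $\varphi=\chi_\varepsilon\eta w/d^2$ gives $\int\chi_\varepsilon(\eta w/d)^2\le C$ uniformly in $\varepsilon$, which proves (5).

**Step 3: removability.** By (5) and the Cauchy–Schwarz inequality,

$$\frac{\eta|\nabla u|}d=\frac{\eta w}d\,|\nabla u|^{1-\gamma}\in L^1(D).$$

Therefore $\int\eta\,\nabla u\cdot\nabla\chi_\varepsilon\to0$. Since $u$ is harmonic in $D_1$, we also have $\int\nabla u\cdot\nabla(\eta\chi_\varepsilon)=0$. In the limit,

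$$\int\nabla u\cdot\nabla\eta=0\qquad\text{for all }0\le\eta\in C_c^\infty(B_1).$$

So the zero extension of $u$ is weakly harmonic in the whole ball $B_1$. By Weyl's lemma it agrees almost everywhere in $B_1$ with a harmonic function $\tilde u$. This function is nonnegative and is positive on $D_1$, so it is positive throughout $B_1$.

Every $\varphi\in C_c^\infty(B_1)$ now equals $(\varphi/\tilde u)\,u$ almost everywhere. Here $\varphi/\tilde u\in C_c^\infty(B_1)$ and $u\in W_0^{1,2}(D)$, so $\varphi\in W^{1,2}_0(D_1)$. Thus $W_0^{1,2}(D_1)=W_0^{1,2}(B_1)$. ∎

## 4. The case $p\ge2$

The expansion of the square in Step 1 is replaced by the following inequality. It is a variant of Burkholder's pointwise inequality for martingale transforms [4], with the same constants.

**Lemma 3.** *Let $p\ge2$ and $\lambda=p(1-1/p)^{p-1}$. For all $a,b\in\mathbb R^n$,*

$$|a+b|^p\le(p-1)^p|b|^p+\lambda\big(|a|^p+p|a|^{p-2}a\cdot b\big).$$

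*Proof.* For $p=2$ this is an identity. Let $p>2$. Bernoulli's inequality gives $\lambda>1$, which settles the case $b=0$. By homogeneity, assume that $|b|=1$.

For fixed $|a|$, the left side is convex in $a\cdot b$ and the right side is affine in $a\cdot b$. So it suffices to consider $a=-tb$ with $t\in\mathbb R$. We must show that

$$F(t)=(p-1)^p+\lambda\big(|t|^p-p|t|^{p-2}t\big)-|t-1|^p\ge0 .$$

The function $F$ is $C^1$ and tends to $+\infty$ as $|t|\to\infty$. At a minimum point $t$,

$$|t-1|^{p-2}(t-1)=\lambda|t|^{p-2}(t-p+1).\tag{7}$$

Multiplying (7) by $t-1$ and substituting into $F$ gives

$$F(t)=(p-1)^p-\lambda(p-1)|t|^{p-2}=(p-1)^p\big(1-(|t|/p)^{p-2}\big).$$

It remains to exclude $|t|>p$. In that case $\xi=1-1/t$ lies in $(1-\frac1p,1+\frac1p)$. Dividing (7) by $|t|^{p-2}t$ shows that $\xi$ is a zero of

$$\Phi(\xi)=\lambda\big(1-m(1-\xi)\big)-\xi^{m},\qquad m=p-1>1 .$$

The function $\Phi$ is strictly concave on $(0,\infty)$, and

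$$\Phi(1-\tfrac1p)=0,\qquad\Phi(1+\tfrac1p)=(1-\tfrac1p)^m\big[1+2m-(1+\tfrac2m)^m\big].$$

The bracket is nonnegative for $m\ge1$. Indeed, it vanishes at $m=1$, and the trapezoid bound $\int_m^{m+2}\frac{dx}x\le\frac1m+\frac1{m+2}$ gives

$$
\frac{\mathrm d}{\mathrm dm}\Big[m\log\big(1+\tfrac2m\big)\Big]=\log\big(1+\tfrac2m\big)-\frac2{m+2}\le\frac{2}{m^2+2m}\le\frac2{1+2m}=\frac{\mathrm d}{\mathrm dm}\log(1+2m).
$$

Hence $\Phi>0$ on $(1-\frac1p,1+\frac1p)$, a contradiction. ∎

**Proposition 4.** *Let $p\ge2$ and $y\in\partial\Omega$. If $K_{p,p}(\Omega\cap B(y,2r))>p-1$ for some $r>0$, then $y$ is $p$-removable.*

*Proof.* Put $\kappa=K_{p,p}(\Omega\cap B(y,2r))$ and $B=B(y,r)$. Let $X=W_0^{1,p}(B)$, with norm $\|\nabla v\|_{L^p}$. For $z\in\mathbb R^n$ with $|z|<r$, set

$$D_z=B\cap(\Omega+z),\qquad d_z(x)=d(x-z),\qquad V_z=W_0^{1,p}(D_z).$$

Each $V_z$ is a closed subspace of $X$. Since $D_z-z\subset\Omega\cap B(y,2r)$, we have $d_z\le2r$ on $D_z$ and

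$$\|v/d_z\|_{L^p(D_z)}\le\frac p\kappa\|\nabla v\|_{L^p(D_z)},\qquad v\in V_z.\tag{8}$$

Because $\kappa>p-1$, we can choose $\alpha$ with

$$\frac1p<\alpha<\frac{\min\{1,\kappa/p\}}{p-1}.\tag{9}$$

Fix $f\in L^\infty(B)$, and define

$$J(v)=\frac1p\int|\nabla v|^p-\int fv,\qquad E(z)=\min_{V_z}J .$$

Let $u=u_z$ be the minimizer. It satisfies $\int|\nabla u|^{p-2}\nabla u\cdot\nabla v=\int fv$ for all $v\in V_z$. The constants below are independent of $z$ and $\varepsilon$.

**Step 1: decay.** Let $\psi=(d_z+\varepsilon)^{-\alpha}$ and $v=u\psi\in V_z$. Put $a=\psi\nabla u$ and $b=u\nabla\psi$. Then $\nabla v=a+b$, $|b|\le\alpha|v|/d_z$, and

$$|a|^p+p|a|^{p-2}a\cdot b=|\nabla u|^{p-2}\nabla u\cdot\nabla(u\psi^p).$$

Lemma 3, inequality (8) and the equation for $u$ give

$$\|\nabla v\|_{L^p}^p\le\Big(\frac{p(p-1)\alpha}\kappa\Big)^p\|\nabla v\|_{L^p}^p+\lambda\int fu\psi^p .$$

By (9), the first coefficient on the right is less than $1$, and

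$$|u|\psi^p\le\frac{|v|}{d_z}\,d_z^{\,1-\alpha(p-1)}\le C\frac{|v|}{d_z}.$$

Using (8) again, we find $\|\nabla v\|_{L^p}^p\le C\|\nabla v\|_{L^p}$. Hence $\nabla v$, $v/d_z$, $b$ and $a$ are all bounded in $L^p(D_z)$. Letting $\varepsilon\to0$ yields

$$\int_{D_z}\big(|\nabla u|^p+|u/d_z|^p\big)\,d_z^{-\alpha p}\le C.\tag{10}$$

**Step 2: $E$ is constant.** Let $|z'|<r$, and now put $\varepsilon=|z-z'|>0$ and $\chi=\min\{1,(d_z/\varepsilon-2)_+\}$. On the support of $\chi$ we have $d_{z'}\ge d_z-\varepsilon\ge\varepsilon$. Approximating $u$ by functions in $C_c^\infty(D_z)$ therefore shows that $\chi u\in V_{z'}$. By (10) and Hölder's inequality,

$$
\begin{aligned}
E(z')-E(z)\le J(\chi u)-J(u)
&\le C\int_{D_z\cap\{d_z\le3\varepsilon\}}\big(|\nabla u|^p+|u/d_z|^p+|u|\big)\\
&\le C\big(\varepsilon^{\alpha p}+\varepsilon^{1+\alpha}\big).
\end{aligned}
$$

The same bound holds with $z$ and $z'$ interchanged. Both exponents exceed $1$. So $E$ has derivative zero everywhere on the ball $\{|z|<r\}$, and it is constant there.

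**Step 3: removability.** Minimizing $J$ first along rays shows that

$$E(z)=-\frac{p-1}p\,\|f\|_{V_z^*}^{p/(p-1)} .$$

Thus $\|f\|_{V_z^*}=\|f\|_{V_0^*}$ for every $f\in L^\infty(B)$. Since $X$ is reflexive and $L^\infty(B)$ separates its points, $L^\infty(B)$ is dense in $X^*$. The equality therefore holds for all $f\in X^*$.

It follows that $V_z$ and $V_0$ have the same annihilator. By the Hahn–Banach theorem, $V_z=V_0$ for all $|z|<r$.

Finally, the sets $D_z$ cover $B$. Given $x\in B$, choose $x_0\in\Omega$ so close to $y$ that $|x-x_0|<r$. Then $x\in D_{x-x_0}$. By a partition of unity, every $\varphi\in C_c^\infty(B)$ is a finite sum of elements of the spaces $V_z$, so it lies in $V_0$. Hence $V_0=X$. ∎

## 5. Proofs of the theorems

### Proof of Theorem D

Write $K_{p,s}=K_{p,s}(D)$.

**Part 1.** Suppose that $y$ is not $2$-removable. By Proposition 2, $K_{2,t}\le t-1$ for $s_n<t\le2$. Apply Lemma 1 and let $t\downarrow s_n$. For $1\le p\le2$ and all real $s$, this gives

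$$K_{p,s}\le K_{2,s}\le s_n-1+|s-s_n|.\tag{11}$$

For $s\ge s_n$ the right side is $s-1$.

**Part 2.** By Lemma 1(a) and Proposition 4, $K_{p,s}\le K_{s,s}\le s-1$.

**Part 3.** We first show that

$$K_{q,q}\le|n-q|\quad\text{if $y$ is $q$-removable.}\tag{12}$$

Choose a ball $B'\subset B$ centred at $y$ with $W_0^{1,q}(\Omega\cap B')=W_0^{1,q}(B')$. Since $d(x)\le|x-y|$, density and Fatou's lemma give

$$K_{q,q}\Big\|\frac{v}{|x-y|}\Big\|_{L^q}\le q\|\nabla v\|_{L^q},\qquad v\in W^{1,q}_0(B').$$

Take $v=|x-y|^{1-n/q}\zeta(\varepsilon\log|x-y|)$, where $0\ne\zeta\in C_c^\infty(-2,-1)$ and $\varepsilon$ is small. Integration in polar coordinates gives

$$K_{q,q}\le|n-q|+q\varepsilon\|\zeta'\|_{L^q}/\|\zeta\|_{L^q}.$$

This proves (12). There are now three cases.

* Let $s\ge2$, so that $p\le s$. By Lemma 1(a), Part 2 and (12),
$$K_{p,s}\le K_{s,s}\le\max\{s-1,|n-s|\}=\max\{s-1,n-s\}.$$
* Let $s<2$ and $n\ge3$, so that $p\le2$. The first case gives $K_{2,2}\le n-2$. By Lemma 1,
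$$K_{p,s}\le K_{2,2}+2-s\le n-s.$$
* Let $s<2$ and $n=2$, so that $p\le2$. If $y$ is $2$-removable, then $K_{2,2}=0$ by (12), and Lemma 1 gives $K_{p,s}\le2-s$. Otherwise (11), with $s_2=\frac32$, gives
$$K_{p,s}\le\tfrac12+|s-\tfrac32|=\max\{s-1,2-s\}.$$

**Sharpness.** We have

$$\operatorname{div}(x_n^{1-s}e_n)=(1-s)x_n^{-s},\qquad\operatorname{div}(|x|^{-s}x)=(n-s)|x|^{-s}.$$

Multiply by $|u|$ and integrate by parts. This gives $K_{1,s}\ge|s-1|$ for the half-space $\{x_n>0\}$, and $K_{1,s}\ge|n-s|$ for $\mathbb R^n\setminus\{0\}$. By Lemma 1(a), these lower bounds hold for every $p\ge1$. ∎

### Proof of Theorems A and B

Theorem B is Part 3 of Theorem D with $s=p$, together with the two examples just given. Theorem A follows from Parts 1 and 3 with $p=s=2$. ∎

### Proof of Theorem C

A bounded domain has a boundary point that is not $q$-removable for any $q$. The upper bound therefore follows from Parts 1 and 2 of Theorem D with $s=p$.

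For the counterexample, it suffices to find a bounded domain with $c=K_{1,1}(\Omega)>0$. Lemma 1 then gives

$$K_{p,p}(\Omega)\ge K_{1,p}(\Omega)\ge c-(p-1)>p-1\qquad\text{for }1\le p<1+c/2 .$$

For $n=2$, let $\Omega=S$ be the von Koch snowflake domain. We use two standard properties of $S$. It is a uniform domain. Its boundary carries a measure $\sigma$ with $\sigma(B(\xi,t))\asymp t^\mu$ for $\xi\in\partial S$ and $0<t\le\operatorname{diam}S$, where $\mu=\log4/\log3>1$. What follows is the chaining argument of [11, 15], carried out at exponent one.

Take a dyadic Whitney decomposition of $S$. For a square $Q$ in it, let $x_Q$ be its centre and $\ell(Q)$ its side length, and put $Q^*=\frac98Q$. The squares $Q^*$ lie in $S$ and have bounded overlap. The set

$$E_Q=\partial S\cap B(x_Q,2d(x_Q))$$

satisfies $\sigma(E_Q)\ge C^{-1}\ell(Q)^\mu$.

By uniformity, there is a constant $A$ with the following property. For each $Q$ and each $\xi\in E_Q$ there are distinct Whitney squares $Q=Q_0,Q_1,\dots$ converging to $\xi$, such that consecutive squares touch, $Q_j\subset AQ$, and $\xi\in AQ_j$.

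Let $u\ge0$ be Lipschitz with compact support in $S$. Telescope the averages of $u$ along this chain and apply the $L^1$ Poincaré inequality. This gives

$$\frac1{|Q|}\int_Qu\le C\sum_{R\subset AQ}\frac{\mathbf 1_{AR}(\xi)}{\ell(R)}\int_{R^*}|\nabla u|,$$

where $R$ runs over Whitney squares. Average over $\xi\in E_Q$ with respect to $\sigma$, and multiply by $\ell(Q)$:

$$\int_Q\frac ud\le C\sum_{R\subset AQ}\Big(\frac{\ell(R)}{\ell(Q)}\Big)^{\mu-1}\int_{R^*}|\nabla u| .$$

For fixed $R$, there are boundedly many squares $Q$ of each dyadic size with $R\subset AQ$, and they all satisfy $\ell(Q)\ge\ell(R)/A$. Since $\mu>1$, summing over $Q$ gives

$$\int_S\frac{u}d\le C\int_S|\nabla u|.\tag{13}$$

For a general $u$, apply (13) to $|u|$. Thus $K_{1,1}(S)>0$.

For $n\ge3$, place a scaled copy of $S$ in the strip $(1,2)\times\mathbb R$, and let

$$\Omega=\{(x',x_n)\in\mathbb R^{n-1}\times\mathbb R:(|x'|,x_n)\in S\}.$$

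This is a bounded domain, and $d(x)=\operatorname{dist}((|x'|,x_n),\partial S)$ in $\Omega$. The Jacobian $|x'|^{n-2}$ of cylindrical coordinates lies between $1$ and $2^{n-2}$ on $\Omega$. Applying (13) in each meridian half-plane and integrating over the angular variable gives $K_{1,1}(\Omega)>0$. ∎

For general background on Whitney chains and Hardy inequalities in irregular domains, see [12].
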